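\documentclass[10pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathsf L}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\title{Almost sure non-uniqueness of Leray--Hopf solutions for the $3D$ fractional Navier--Stokes equations with supercritical Gaussian initial data}
\author{Claude}
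\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the unforced $3D$ Navier--Stokes equations with dissipation $(-\Delta)^\alpha$, started from a homogeneous Gaussian field with energy spectrum $k^{-1-2h}$. If $0<h<1-2\alpha$, we prove that almost surely there is a continuum of global Leray--Hopf solutions, which separate and lose energy anomalously from time zero on. For $\alpha<\frac13$ they satisfy the strong energy inequality. The condition is sharp: if $h>1-2\alpha$, Leray--Hopf solutions are almost surely unique for a short time. For Kolmogorov's spectrum the threshold is $\alpha=\frac13$. The proof combines convex integration with an eddy viscosity model whose stress is limited by the energy it has already dissipated.
\end{abstract}

\tableofcontents

\section{Introduction}
We study the uniqueness of Leray--Hopf solutions to the unforced $3D$ fractional Navier--Stokes equations (NSE)
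\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+(-\Delta)^\alpha u+\nabla p=0,\qquad \dv u=0,
\end{equation}
on $\T^3$, where $0<\alpha<1$, with the random initial velocity
\begin{equation}\label{data}
u_0=u_*+\varsigma G_h,\qquad G_h(x)=\sum_{k\in\mathbb Z^3\setminus\{0\}}|k|^{-\frac32-h}X_ke^{ik\cdot x}.
\end{equation}
Here $h,\varsigma>0$, and $u_*$ is a deterministic $C^1$ velocity field, for instance zero. The $X_k$ are standard complex Gaussian vectors in $k^\perp$, independent except that $X_{-k}=\overline{X_k}$. The field $G_h$ has energy spectrum $k^{-1-2h}$, so $h=\frac13$ gives Kolmogorov's law.

\textbf{Main result.}
An eddy of $G_h$ of size $\ell$ turns over in time $\ell^{1-h}$ and is damped in time $\ell^{2\alpha}$. We show that the comparison of these two times decides uniqueness. If $h>1-2\alpha$, almost every datum has a locally unique Leray--Hopf solution. If $h<1-2\alpha$, almost every datum has infinitely many. See Theorem \ref{main}.

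\textbf{State of the art: deterministic regime.}
Convex integration gave non-unique unforced Leray--Hopf solutions for $\alpha<\frac15$ in \cite{CDD} and for $\alpha<\frac13$ in \cite{DR}. For $\alpha<\frac12$, \cite{CDD} constructs continuous weak solutions without an energy inequality. Gorini \cite{Gor} proved that the data with non-uniqueness, called wild, are dense in $L^2$ for $\alpha<\frac13$, following results for the Euler equations \cite{SW,DS,DRS}. For $\alpha=1$, non-uniqueness was shown with a force in \cite{ABC} and without one in \cite{HWY,HQSZ}. In these works the datum or the force is designed together with the solutions. They do not tell whether a typical rough velocity field is wild.

\textbf{Stochastic regime.}
Lange, Rehmeier and Schenke \cite{LRS} treat \eqref{NS} with transport noise, for $\alpha$ below about $10^{-8}$ and with the energy inequality on a short random interval. Their datum is again produced by the proof, and they leave the size of the set of such data open. This question is our starting point. When the randomness is placed in the datum, one usually obtains existence or uniqueness beyond the deterministic theory \cite{BT,NPS,LW}. The probabilistic scaling heuristic \cite{DNY} predicts where such results should end.

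\textbf{Our contribution.}
We prove that for \eqref{NS} uniqueness itself fails, with probability one, in the whole supercritical range of finite-energy Gaussian data. To our knowledge this is the first almost sure non-uniqueness theorem for Leray--Hopf solutions with Gaussian data. It covers all $\alpha<\frac12$, and for small $\alpha$ it applies to data that are almost Lipschitz. An arbitrarily small Gaussian perturbation makes any smooth datum wild. We do not treat transport noise; the other limits of the result are listed in Remark \ref{rem}.

\textbf{Proof and main novelties.}
As in Sz\'ekelyhidi's treatment of the vortex sheet \cite{Sz}, we first construct a subsolution attaining $u_0$. Its Reynolds stress must be small compared with the energy it has lost. This forces us to follow the small eddies for many turnover times, far beyond any regularity theory. Three ingredients make this possible.
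\begin{itemize}
\item We use an eddy viscosity whose total stress is a fixed small multiple of the energy $D(t)$ dissipated so far, and which acts only where the strain is largest. The time integral of the maximal strain is then controlled by $\log D$.
\item At every small scale, a Gaussian field resembles a strong steady shear flow at a positive proportion of points. These regions persist unless $D$ is large. Together with the first ingredient, this bounds $D$ from below.
\item A weighted energy estimate shows that energy cannot concentrate. All bounds then agree with dimensional analysis up to arbitrarily small powers, which gives the sharp threshold.
\end{itemize}
We then remove the stress by two convex integration schemes. The first adapts the proof of Onsager's conjecture \cite{Is,BDSV,DR} and suffices for $\alpha<\frac13$. The second reaches $\alpha<\frac12$ by using high-order WKB waves and concentrating the errors in time.

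\textbf{Further literature.}
Concentration of errors in time goes back to \cite{Buc,BCV,CL}; see \cite{DH,BHP} for H\"older solutions. Expansions for large-amplitude oscillations in the Euler equations were developed in \cite{Che}. The exponent $\frac12$ was reached for the Euler equations by spatial intermittency in \cite{BMNV}. Norm inflation for \eqref{NS} is proved in \cite{TX}.

\textbf{Organisation of the paper.}
Section \ref{s2} states the main result. Section \ref{s3} reduces it to three propositions, which are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}. The appendices contain a weighted estimate and the proof of uniqueness.

\paragraph{Notation.}
The torus $\T^3=\R^3/(2\pi\mathbb Z)^3$ carries the normalized measure, and $\|\cdot\|_p$ is the spatial $L^p$ norm. Velocity fields on $\T^3$ are divergence-free with zero mean. We write $\PP$ for the Leray projector, $S(v)$ for the symmetric gradient, and $\RR$ for the usual symmetric inverse divergence, a multiplier of order $-1$ \cite{BDSV}. The smooth Fourier cutoff $P_\lambda$ equals one for $|k|\le\lambda/2$ and zero for $|k|\ge\lambda$. We set $\jx=(1+|x|^2)^{1/2}$, $\LL=(-\Delta)^\alpha$, $\|v\|_\alpha^2=\int\LL v\cdot v$ and
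\[
\NN(v)=\partial_tv+\PP(v\cdot\nabla v)+\LL v,\qquad
\EE_v(t)=\|v(t)\|_2^2+2\int_0^t\|v\|_\alpha^2.
\]
The time $T$ may be decreased finitely many times without mention.

\section{Leray--Hopf solutions and main result}\label{s2}
\subsection{Leray--Hopf solutions}
\begin{dfn}
A \emph{Leray--Hopf solution} with datum $u_0$ is a distributional solution $u\in C_{\rm w}([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^\alpha)$ of \eqref{NS} with $u(0)=u_0$ and $\EE_u(t)\le\|u_0\|_2^2$ for all $t\ge0$. It satisfies the \emph{strong energy inequality} if moreover $\EE_u(t)\le\EE_u(t')$ for a.e.\ $t'$ and all $t\ge t'$.
\end{dfn}
The first notion is that of \cite{ABC,HWY}, and the second that of \cite{CDD,DR}. Solutions in the stronger sense exist for every $u_0\in L^2$ \cite{CDD}.

\subsection{Main result}
\begin{theorem}\label{main}
Let $0<\alpha<1$ and $h>0$, and let $u_0$ be given by \eqref{data}. Almost surely the following hold.
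\begin{enumerate}[(i)]
\item If $h>1-2\alpha$, there is $T>0$ such that all Leray--Hopf solutions with datum $u_0$ coincide on $[0,T]$.
\item If $h<1-2\alpha$, put $\sigma=\frac{2h}{1-h}$. For every sufficiently small $\delta>0$ there are $T>0$ and Leray--Hopf solutions $u^\vartheta$, $\vartheta\in[\frac14,\frac12]$, with datum $u_0$, which are continuous on $(0,T]\times\T^3$ and satisfy
\[
\EE_{u^\vartheta}(t)\le\|u_0\|_2^2-\tfrac18t^{\sigma+\delta},\qquad 0<t\le T.
\]
Any two of them differ on every interval $[0,t]$, $t>0$.
\item If $h<1-2\alpha$ and $\alpha<\frac13$, these solutions can be chosen to satisfy the strong energy inequality, with $\EE_{u^\vartheta}$ strictly decreasing on $[0,T]$.
\end{enumerate}
\end{theorem}

\begin{rem}\label{rem}
\begin{enumerate}[(i)]
\item For $h=\frac13$, uniqueness holds if $\alpha>\frac13$ and fails if $\alpha<\frac13$, in either sense of solution. Here $\sigma=1$, so up to the factor $t^\delta$ the energy is lost at least at the constant rate predicted by Kolmogorov's theory.
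\item Parts (ii) and (iii) hold for every datum with the two properties in Lemma \ref{spots}.
\item We do not decide the critical case $h=1-2\alpha$. For $\frac13\le\alpha<\frac12$ we obtain the energy inequality only from time zero.
\end{enumerate}
\end{rem}

\subsection{Reformulation via subsolutions}
Except in Appendix \ref{sB}, we assume $0<h<1-2\alpha$ from now on. A \emph{subsolution} on a time interval is a pair $(v,R)$, with $v$ continuous in $L^2$, $\nabla v$ and $R$ locally bounded, and $R$ symmetric, such that $\NN(v)=\PP\dv R$. Testing with $v$ gives
\begin{equation}\label{bal}
\tfrac{d}{dt}\|v\|_2^2+2\|v\|_\alpha^2=-2\int R:\nabla v.
\end{equation}

\begin{lem}\label{diff}
If $v-v'=\PP\dv Z$ with $Z$ symmetric, then
\[
\NN(v)-\NN(v')=\PP\dv\big[(\partial_t+v\cdot\nabla+\LL+\CC_{v,v'})Z\big].
\]
Here $\CC_{v,v'}Z$ is a finite sum of terms $M_1(\partial\hat v\,M_2Z)$, where $\hat v\in\{v,v'\}$ and $M_1,M_2$ are Fourier multipliers of order zero.
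\end{lem}
\begin{proof}
Let $d=v-v'=\dv Z-\nabla q$, with $q=\Delta^{-1}\dv\dv Z$. Write $d_j=\partial_kB_{jk}$ with the antisymmetric matrix $B_{jk}=\Delta^{-1}(\partial_kd_j-\partial_jd_k)$. Modulo a gradient,
\[
(v\cdot\nabla d+d\cdot\nabla v')_i=\partial_j(v\cdot\nabla Z_{ij})+\partial_k\big(-Z_{ij}\partial_jv_k+q\,\partial_iv_k+B_{jk}\partial_jv_i'\big).
\]
Define $\CC_{v,v'}Z$ by applying $\RR$ to the last term.
\end{proof}

\section{Structure and conclusion of the proof}\label{s3}
\paragraph{Step 1: A subsolution with an energy deficit.}
\begin{prop}\label{P1}
Almost surely, for all $c,\delta\in(0,1)$ there are $T>0$ and a subsolution $(v,R)$ on $(0,T]$, with $v(t)\to u_0$ in $L^2$ as $t\to0$, such that $\DD=\|u_0\|_2^2-\EE_v$ satisfies
\[
\|\nabla v\|_\infty\le t^{-1-\delta},\qquad\|R\|_\infty\le t^{\sigma-\delta},\qquad\DD\ge t^{\sigma+\delta},\qquad\|R\|_1\le c\DD.
\]
\end{prop}

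\paragraph{Step 2: Convex integration.}
A \emph{scale} is a pair $(\Omega,\rho)$ of powers of $t$ with $\Omega\ge1/t$ and $\rho\le1$. Its frequency is $\lambda=\Omega/\sqrt\rho$. It is \emph{$\eta$-inertial} if $\Omega\ge\lambda^{2\alpha+\eta}$. A subsolution has \emph{size} $(\Omega,\rho)$ if $\|\nabla v\|_\infty\le\Omega$ and $\|R\|_\infty\le\rho$.

\begin{prop}[Main iterative proposition]\label{P2}
There is an absolute constant $c_0>0$ such that for every $\eta>0$ and all sufficiently small $\epsilon>0$ there is $T_*>0$ with the following property. Let $(v,R)$ be a subsolution of $\eta$-inertial size $(\Omega,\rho)$ on $(0,T]$, $T\le T_*$, and put $K=\lambda^{\epsilon^2}$. Let $E(t)$ be such that $\Gamma=E-\|v\|_2^2$ is locally Lipschitz and
\begin{equation}\label{gap}
\rho/K\le\Gamma\le\rho,\qquad|\dot\Gamma|\le\Omega\rho,\qquad\|R\|_1\le c_0\Gamma.
\end{equation}
Then there is a subsolution $(v',R')$ on $(0,T]$ of size $\Omega'=K^5\lambda^\epsilon\Omega$, $\rho'=K^5\lambda^{-\epsilon}\rho$, which satisfies \eqref{gap} for this scale and the same $E$, and
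\begin{equation}\label{incr}
\|v'-v\|_\infty^2\le K\rho,\qquad\big|\|v'\|_\alpha^2-\|v\|_\alpha^2\big|\le\lambda^{2\alpha+\epsilon}\rho.
\end{equation}
\end{prop}

\begin{prop}\label{P3}
For all $\eta,\epsilon>0$ there is $T_*>0$ with the following property. For every subsolution $(v,R)$ of $\eta$-inertial size $(\Omega,\rho)$ on $(0,T]$, $T\le T_*$, there is a continuous weak solution $u$ of \eqref{NS} on $(0,T/2]\times\T^3$ with
\[
\|u-v\|_\infty^2+\big|\|u\|_2^2-\|v\|_2^2\big|\le\lambda^\epsilon\rho,\qquad
\int_0^t\|u\|_\alpha^2\le\int_0^t\|v\|_\alpha^2+\int_0^{2t}\lambda^{2\alpha+\epsilon}\rho.
\]
\end{prop}

\paragraph{Step 3: Conclusion.}
We prove parts (ii) and (iii) of Theorem \ref{main}. Fix $0<\eta\le1-h-2\alpha$, with $2\alpha+\eta\le\frac23$ if $\alpha<\frac13$. Take $\epsilon$ small in terms of $\eta,\alpha,h$, and $\delta<\epsilon^2/5$. Let $(v,R)$ be given by Proposition \ref{P1} with $c=c_0/2$, and set
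\[
\Omega_0=t^{-1-\delta},\qquad\rho_0=t^{\sigma-3\delta},\qquad
E(t)=\|u_0\|_2^2-2\int_0^t\|v\|_\alpha^2-\vartheta t^{\sigma+\delta}.
\]
Then $\lambda_0=t^{-1/(1-h)+\delta/2}$, so the scale is $\eta$-inertial. By \eqref{bal}, $|\dot\DD|\le2t^{\sigma-1-2\delta}$, and $\DD(0+)=0$. Hence $\Gamma=\DD-\vartheta t^{\sigma+\delta}\ge\DD/2$ satisfies \eqref{gap}. Moreover, as $t\to0$,
\begin{equation}\label{small}
\lambda_0^{-\epsilon/2}\rho_0=o(t^{\sigma+\delta}),\qquad\lambda_0^{2\alpha+3\epsilon}\rho_0=o(t^{\sigma+\delta-1}).
\end{equation}

Apply Proposition \ref{P2} once. The new frequency is $\lambda_1=K^{5/2}\lambda_0^{1+3\epsilon/2}$, and the new scale is $\frac\eta2$-inertial. Then apply Proposition \ref{P3} with $\epsilon/4$ in place of $\epsilon$. By \eqref{small}, the resulting solution $u=u^\vartheta$ satisfies, uniformly in $\vartheta$,
\[
\|u\|_2^2=E+o(t^{\sigma+\delta}),\qquad\EE_u\le\|u_0\|_2^2-(\vartheta+o(1))t^{\sigma+\delta}.
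\]

If $\alpha<\frac13$, we iterate Proposition \ref{P2} instead. Since $\Omega'/\Omega\ge(\lambda'/\lambda)^{2/3}$, all scales are $\eta$-inertial. The right-hand sides of \eqref{incr} decrease at least by a factor $4$ at each step. So the iterates converge uniformly to a weak solution $u$ with
\[
\|u\|_2^2=E,\qquad\|u\|_\alpha^2\le\|v\|_\alpha^2+2\lambda_0^{2\alpha+\epsilon}\rho_0.
\]
By \eqref{small}, $\dot\EE_u\le-(\vartheta(\sigma+\delta)+o(1))t^{\sigma+\delta-1}<0$.

In both cases $\|u-v\|_\infty\to0$ as $t\to0$, so $u$ attains $u_0$ in $L^2$. Different values of $\vartheta$ give different kinetic energies at all sufficiently small times. After time $T$ we continue $u$ by a solution with datum $u(T)$ that satisfies the strong energy inequality. \qed

\section{Proof of Proposition \ref{P1}}\label{s4}
Put $\ell=\ell(t)=t^{1/(1-h)}$, so that $\ell^h=\ell/t=t^{\sigma/2}$. Note that $t\ell^{-2\alpha}$ is a positive power of $t$. Fix $s$ with $\max(1,2h)<s<2$. Let $\chi$ be the multiple of $\jx^{-3-s}$ with unit mass on $\R^3$, and put $\chi_L=L^{-3}\chi(\cdot/L)$ and $H=L^2(\R^3,\chi\,dx)$.

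\subsection{The initial datum}
For $y\in\T^3$ let $F_L(y)=L^{-h}\big(u_0(y+L\,\cdot)-\chi_L*u_0(y)\big)\in H$.

\begin{lem}\label{spots}
Almost surely the following hold.
\begin{enumerate}[(a)]
\item $u_0\in C^{h'}$ for every $h'<h$.
\item For all $A\in\mathbb N$ and $\iota>0$ there is $p>0$ such that, for all sufficiently small $L\in2^{-\mathbb N}$, the set $\{y:\|F_L(y)-A\sin(x_2)e_1\|_H^2<\iota\}$ has measure at least $p$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $\mathbf E|G_h(x)-G_h(x')|^2\lesssim|x-x'|^{2h}$, so (a) follows from Kolmogorov's criterion. For (b), fix $2h<s'<s$. The contribution of $u_*$ to $F_L$ is $O(L^{s'/2-h})$ in $H$, so we may assume $u_*=0$. We use standard facts on Gaussian measures \cite{Bog}.

The law of $F_L(y)$ is centered Gaussian and independent of $y$. By the increment bound and $s>2h$, these laws are tight in $H$. Cover a compact set of probability $\frac12$ by finitely many balls of radius $r$. Anderson's inequality then gives $\inf_L\mathbf P(\|F_L\|_H\le r)>0$ for each $r>0$.

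The field $U=A\sin(x_2)e_1$ is a limit in $H$ of odd divergence-free fields $\tilde U\in C_c^\infty$, obtained by cutting off its stream function. The periodizations of $L^h\tilde U((\cdot-y)/L)$ are bounded in the Cameron--Martin space $H^{3/2+h}(\T^3)$ as $L\to0$. So the Cameron--Martin formula gives $\liminf_{L\to0}\mathbf P(\|F_L-U\|_H\le r)>0$ for each $r>0$.

Consequently $N_L=\int(1-\iota^{-1/2}\|F_L(y)-U\|_H)_+\,dy$ has mean at least $2p>0$ for small $L$. For periodic $f$,
\[
\int\|f(y+L\,\cdot)-\chi_L*f(y)\|_H^2\,dy=\sum_k(1-\hat\chi(Lk)^2)|\hat f_k|^2\lesssim L^{s'}\sum_k|k|^{s'}|\hat f_k|^2.
\]
Thus $N_L$ is a Lipschitz function of $(X_k)\in\ell^2$ with constant $O(L^{s'/2-h})$. The Gaussian Poincar\'e inequality gives $\operatorname{Var}N_L\lesssim L^{s'-2h}$. By Borel--Cantelli, $N_L\ge p$ for all small dyadic $L$. It suffices to consider countably many $\iota$.
\end{proof}

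We fix such a datum. The rest of the argument is deterministic.

\subsection{An eddy viscosity model with feedback}
Let $\kappa=c/6$. The parameters below are chosen in the order $\gamma,T,t_0,\varepsilon,M$, with $M$ large and the others small. In particular $T$ does not depend on $t_0$. For $t\ge t_0$ we solve
\begin{equation}\label{model}
\begin{gathered}
\NN(V)+\varepsilon\Delta^6V=\PP\dv\Sigma,\qquad\dot D=2\int\Sigma:S,\qquad S=S(V),\\
\Sigma=\kappa DM(|S|-g)_+\frac S{|S|},\qquad
g(t)=\min\Big\{g\ge\frac1t:M\int(|S|-g)_+\le1\Big\},
\end{gathered}
\end{equation}
with $V(t_0)=e^{\varepsilon\Delta}u_0$ and $D(t_0)=(4t_0)^{\sigma+\gamma}$.

The number $g$ is a $1$-Lipschitz function of $S\in L^\infty$, so \eqref{model} is a semilinear parabolic system, locally well-posed in $H^8\times\R$. It conserves
\begin{equation}\label{cons}
\|V\|_2^2+2\int_{t_0}^t\big(\|V\|_\alpha^2+\varepsilon\|\Delta^3V\|_2^2\big)+D.
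\end{equation}
Since $\|\Sigma\|_1\le\kappa D$, both $\Sigma$ and $V\otimes V$ are bounded in $L^1\subset H^{-2}$. Parabolic smoothing therefore bounds $V$ in $H^8$ on $[t_0,1]$, independently of $M$. So the solution exists on this interval, and it lies in $L^2_tH^{12}$ because $\dv\Sigma$ is bounded. As $S$ is Lipschitz uniformly in $M$, we can take $M$ so large that
\[
\|S\|_\infty\le g+1\le2g.
\]

We have $\Sigma:S\ge g|\Sigma|$, and $\|\Sigma\|_1=\kappa D$ whenever $g>1/t$. Hence $\dot D\ge2g\|\Sigma\|_1\ge2\kappa D(g-1/t)$, which gives the key inequality
\begin{equation}\label{key}
\int_{t'}^tg\le\log\frac t{t'}+\frac1{2\kappa}\log\frac{D(t)}{D(t')}.
\end{equation}
At fixed $t$, $\Sigma$ is a monotone function of $S$, so $\partial_i\Sigma:\partial_iS\ge0$. Testing with $-\Delta V$ thus gives
\begin{equation}\label{H1}
\tfrac d{dt}\|\nabla V\|_2\le2g\|\nabla V\|_2.
\end{equation}

\subsection{A weighted energy estimate}
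Let $\ell(t_0)\le L\le1$ and $0\le\omega\le1/L$, and put $U=\omega L\sin(x_2/L)e_1$. Let $Y(t,y)$ be the flow of $\chi_L*V$ with $Y(t_0,y)=y$. It preserves measure. For $x\in\R^3$ set
\[
W=V(x+Y)-\dot Y,\qquad w=W-U,\qquad e=\int\chi_L|w|^2,\qquad m=\int\chi_L|\Sigma(x+Y)|.
\]
Then $\int\chi_Lw=0$ and $\int m\,dy=\|\Sigma\|_1$.

\begin{lem}\label{local}
With $\xi=\sqrt e/L$ and $\beta=\xi+\xi^{1/9}(g+\omega)^{8/9}$,
\[
\dot e+gm\le C(\beta+\omega+L^{-2\alpha})e+C(\xi+\omega)m+L^{2-2\alpha}\omega^2+\mathsf r.
\]
Here $C=C(s,\alpha)$, and $\int|\mathsf r|\,dt\to0$ as $\varepsilon\to0$, uniformly in $y,L,\omega$.
\end{lem}
\begin{proof}
Rescale $x$ and $V$ by $L$. This replaces $\chi_L$ by $\chi$, $\LL$ by $L^{-2\alpha}\LL$, and $e$ by $\xi^2$. We suppress the translation by $Y$.

On the unit ball, Korn's inequality in $L^{12}$ and interpolation give
$\|f\|_{C^{1/2}}\lesssim\|f\|_2+\|f\|_2^{1/9}\|S(f)\|_\infty^{8/9}$.
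Since $s<2$, the mean square of $w$ on a centered ball of radius $r\ge1$ is $O(r^2\xi^2)$. By scaling,
\begin{equation}\label{growth}
|w(x)|+\jx^{1/2}[w]_{C^{1/2}(B(x,\jx/2))}\lesssim\beta\jx.
\end{equation}

Let $q=\Delta^{-1}(\nabla\chi\cdot w)$ on $\R^3$. The function $\nabla\chi\cdot w=\dv(\chi w)$ has vanishing moments of orders zero and one. Lemma \ref{weights}, with $\nu=1+s/2$ and $\nu=s$, gives
\begin{equation}\label{press}
\|\jx\chi^{-1/2}\nabla^2q\|_2\lesssim\xi,\qquad|\nabla^2q|\lesssim\beta\chi.
\end{equation}
We test the equation for $w$ with the divergence-free field $\chi w-\nabla q$. This is legitimate because $q=O(|x|^{-3})$ and $\nabla q=O(|x|^{-4})$. The pressure and $\ddot Y$ drop out, and $U\cdot\nabla U=0$. We obtain
\begin{align*}
\tfrac12\tfrac d{dt}\xi^2={}&\tfrac12\int|w|^2W\cdot\nabla\chi-\int\chi\,w\otimes w:\nabla U-\int(w\otimes W+U\otimes w):\nabla^2q\\
&-\int\chi\,\Sigma:(S-\nabla U)+\int\Sigma:(\nabla^2q-w\otimes\nabla\chi)\\
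&-L^{-2\alpha}\int\chi w\cdot(\LL w+U)-\varepsilon L^{-12}\int\chi w\cdot\Delta^6W.
\end{align*}
By \eqref{growth} and \eqref{press}, the first line is $O((\beta+\omega)\xi^2)$. The second is at most $(-g+C\beta+C\omega)\int\chi|\Sigma|$. By Young's inequality, $C\beta\le g/2+C'(\xi+\omega)$.

Split the kernel of $\LL$ smoothly into a part supported in $|x|\le2$, defining $\LL_0$, and a smooth integrable part $\mathcal K$. We have $w\cdot\LL_0w\ge\frac12\LL_0|w|^2$ and $|\LL_0\chi|\lesssim\chi$. Lemma \ref{weights} with $\nu=s/2$ gives $\|\chi^{-1/2}\mathcal K*(\chi w)\|_2\lesssim\xi$. Hence $-\int\chi w\cdot\LL w\lesssim\xi^2$. Also $2|\int\chi w\cdot U|\le\xi^2+\omega^2$.

In the last term we integrate by parts six times. The top-order contribution is nonpositive, and the rest is at most $C(t_0)\varepsilon(1+\|V\|_{H^5})\|V\|_{H^6}$. By \eqref{cons} and interpolation, its time integral is $O(\varepsilon^{1/12})$.
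\end{proof}

\subsection{Lower bound for the dissipated energy}
\begin{lem}\label{lower}
There is $T>0$, independent of $t_0$, such that $D(t)>t^{\sigma+\gamma}$ on $[t_0,T]$ for all sufficiently small $\varepsilon$.
\end{lem}
\begin{proof}
Suppose that equality first occurs at $t_1\le T$. Since $D$ is nondecreasing, $t_1\ge4t_0$. With $\Theta=1+(\sigma+1)/(2\kappa)$, \eqref{key} gives
\begin{equation}\label{typeI}
\int_t^{t_1}g\le\Theta\log\frac{t_1}t\qquad(t_0\le t\le t_1).
\end{equation}
H\"older's inequality on dyadic intervals then yields $\int_{t_0}^{t_1}g^{8/9}\le C(\Theta)t_1^{1/9}$.

Take a dyadic $L\in[\ell(t_1),2\ell(t_1))$ and $\omega=AL^{h-1}$. Since $\int g\|\Sigma\|_1\,dt\le D(t_1)$, Lemma \ref{spots}(b) provides a point $y$ with
\[
e(t_0)\le2\iota L^{2h},\qquad\int_{t_0}^{t_1}gm\le\frac{D(t_1)}p\le\frac{t_1^\gamma}pL^{2h}.
\]
As long as $e\le L^{2h}$, we have $\xi+\omega\le(1+A)/t_1\le(1+A)g$, and the time integral of $\beta+\omega+L^{-2\alpha}$ is at most $C(\Theta,A)$. Lemma \ref{local} and Gronwall's inequality give
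\[
e\le C(\Theta,A)\big(\iota+t_1^\gamma/p+t_1L^{-2\alpha}+o_{\varepsilon\to0}(1)\big)L^{2h}.
\]
Given $A$, we choose $\iota$, then $T$, then $\varepsilon$, so that the right-hand side is smaller than $L^{2h}$. Then $e\le L^{2h}$ on all of $[t_0,t_1]$.

Test $S_{12}(W)=\frac\omega2\cos(x_2/L)+S_{12}(w)$ against a nonnegative bump supported in $|x|\le L$. This gives $2g\ge\|S\|_\infty\ge(c_1A-C_1)/t_1$, with constants independent of $A$. For $A$ large in terms of $\Theta$, this contradicts \eqref{typeI} at $t=t_1/2$.
\end{proof}

\subsection{Upper bounds}
We write $X\lessapprox X'$ if $X\le t^{-C\gamma}X'$ for $t\le T$, with $C$ independent of $\gamma$, $t_0$, $\varepsilon$ and $M$.

By Lemma \ref{lower}, \eqref{cons} and \eqref{key}, the integral of $g$ over $[\max(t_0,t/2),t]$ is $O(\log(1/t))$. Hence $\int_{t_0}^tg^{8/9}\lesssim t^{1/9}\log(1/t)$.

Fix $t$, and use Lemma \ref{local} on $[t_0,t]$ with $\omega=0$ and $L=\ell(t)^{1-\gamma}$. Lemma \ref{spots}(a) gives $e(t_0)\le t^{-\gamma}L^{2h}$ for every $y$. As long as $e\le4t^{-\gamma}L^{2h}$, we have $t\xi\le2t^{\gamma/2}$. Then $C\xi\le g/2$, and the time integral of $\beta+L^{-2\alpha}$ tends to zero with $t$. By continuity and Gronwall's inequality,
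\begin{equation}\label{uloc}
e(t')+\tfrac12\int_{t_0}^{t'}gm\le2t^{-\gamma}L^{2h}\lessapprox t^\sigma\qquad(t_0\le t'\le t,\ y\in\T^3).
\end{equation}
Averaging in $y$ and using $\dot D\le4g\|\Sigma\|_1$, we get $D\lessapprox t^\sigma$. For $t\ge2t_0$, \eqref{key} and Lemma \ref{lower} now give $\int_{t/2}^tg\le C\gamma\log(1/t)$. In particular $g\lessapprox1/t$ at some time in $[t/2,t]$, and \eqref{H1} yields
\begin{equation}\label{ens}
\|\nabla V(t)\|_2\lessapprox1/t.
\end{equation}

\subsection{Smoothing and passage to the limit}
Let $t\ge2t_0$ and $r=t^{n\gamma}\ell$. By \eqref{ens} we can choose $n\ge1$, independent of $\gamma$, with $r\|\nabla V\|_2\le t^{\sigma/2+\gamma}$. A bar denotes $e^{r^2\Delta}$. Then $\NN(\bar V)=\PP\dv(\bar\Sigma+Q)$, where
\[
Q=\bar V\otimes\bar V-\overline{V\otimes V}+(4r\dot r-2\varepsilon\Delta^5)S(\bar V).
\]
Moreover $\|Q\|_1\lesssim r^2\|\nabla V\|_2^2+r^2\|\nabla V\|_2/t+O(\varepsilon)$, so $\|Q\|_1\le\kappa D$.

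For $0\le k\le7$, the $k$-th derivatives of the heat kernel are $\lessapprox\ell^{-k}\chi_L$ pointwise. The gradient of $\bar V$ and the tensor $Q$ are unchanged if a constant is subtracted from $V$. So \eqref{uloc} gives, for $0\le k\le6$,
\[
\|\nabla^{k+1}\bar V\|_\infty\lessapprox\ell^{-k}/t,\qquad\|\nabla^kQ\|_\infty\lessapprox\ell^{-k}t^\sigma.
\]
Let $X$ be a trajectory of $\bar V$, and choose $y$ with $Y(t,y)=X(t)$. On $[t/2,t]$ we have $|\bar V-\chi_L*V|\lessapprox\ell/t$ and $|\nabla\chi_L*V|\lesssim1/t$. Hence $|X-Y|\lessapprox\ell$ and $|\nabla^k\bar\Sigma(X)|\lessapprox\ell^{-k}m$. Since $g\ge1/t$, \eqref{uloc} gives
\[
\int_{t/2}^t|\nabla^k\bar\Sigma(X(t'),t')|\,dt'\lessapprox\ell^{-k}t^{1+\sigma}.
\]

We have no comparable bound on $\bar\Sigma$ at a fixed time, so we average along trajectories. Let $\tau=t^{1+n'\gamma}$ with $n'$ so large that $\tau\|\nabla\bar V\|_\infty\le t^\gamma$, and solve
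\[
(\partial_t+\bar V\cdot\nabla)Z+Z/\tau=\bar\Sigma+Q,\qquad Z(2t_0)=0.
\]
Since $\tau D$ is increasing, $\|Z\|_1\le2\kappa\tau D$. Next differentiate the equation and integrate along trajectories. The damping over a dyadic interval at time $t'$ is at least $\exp(-c'(t')^{-\gamma})$, which makes the times before $t/2$ negligible. By induction on $k$,
\[
\|\nabla^kZ\|_\infty\lessapprox\ell^{-k}t^{1+\sigma},\qquad0\le k\le5,
\]
with exponents that do not depend on $n'$.

By Lemma \ref{diff}, the pair
\[
v=\bar V-\PP\dv Z,\qquad R=Z/\tau-\LL Z-\CC_{\bar V,v}Z
\]
is a subsolution. Multipliers of order zero cost at most $t^{-\gamma}$ in the supremum norm, by interpolation in H\"older spaces. So $\|\nabla v\|_\infty\lessapprox1/t$ and $\|R\|_\infty\lessapprox t^\sigma$. Further,
\[
\|\CC_{\bar V,v}Z\|_2\lessapprox t^{-1}\big(\|Z\|_1\|Z\|_\infty\big)^{1/2}\lessapprox(\tau/t)^{1/2}t^\sigma,\qquad
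\|\LL Z\|_\infty\lessapprox t\ell^{-2\alpha}t^\sigma.
\]
Integration by parts, and the fact that the heat flow decreases both norms, give
\[
\|v\|_2^2-\|V\|_2^2\le\|\nabla(v+\bar V)\|_\infty\|Z\|_1\lessapprox(\tau/t)t^\sigma,\qquad
\|v\|_\alpha^2-\|V\|_\alpha^2\lessapprox\ell^{-2\alpha}t^\sigma.
\]
Choose $n'$ large and then $\gamma$ small. By Lemma \ref{lower} these errors, the last one after integration in time, are $o(D)$. With \eqref{cons} we conclude that
\begin{equation}\label{last}
\|R\|_1\le3\kappa D,\qquad\|v(t)\|_2^2+2\int_{2t_0}^t\|v\|_\alpha^2\le\|u_0\|_2^2+D(t_0)-\tfrac12D(t).
\end{equation}

Finally let $t_0\to0$ and $\varepsilon=\varepsilon(t_0)\to0$. Along a subsequence, locally in $(0,T]$, $v$ converges uniformly and $R$ converges weakly-$*$ in $L^\infty$. The limit is a subsolution with the required upper bounds, if $\gamma$ is small in terms of $\delta$. By \eqref{last} and lower semicontinuity, its deficit satisfies $2\DD(t)\ge\limsup D(t)$. Hence $\DD\ge\frac12t^{\sigma+\gamma}$ and $\|R\|_1\le6\kappa\DD$. The fields $V$ are uniformly Lipschitz in time with values in $H^{-12}$, and $\|v-V\|_{H^{-2}}\lesssim r+t$. So the limit attains $u_0$ weakly, and strongly because $\DD\ge0$. \qed

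\section{Proof of the main iterative proposition}\label{s5}
\subsection{Preliminaries}
We write $f\prec_\lambda X$ if
\[
\|\nabla^kf\|_\infty\le C_{k,\nu}\lambda^{k+\nu}X\qquad\text{for all }k\ge0,\ \nu>0.
\]
The constants depend only on the fixed exponents and on the constants in the hypotheses. This relation is multiplicative, is preserved by multipliers of order zero, and implies $\LL f\prec_\lambda\lambda^{2\alpha}X$. We always take $\lambda$ large, so any fixed positive power of $\lambda$ absorbs finitely many of the constants.

\begin{lem}\label{tools}
Let $c>0$ and $\tau\Omega\le\lambda^{-c}$. On a time interval of length $O(\tau)$ the following hold, with $\prec\,=\,\prec_\lambda$.
\begin{enumerate}[(a)]
\item If $\nabla v(0)\prec\Omega$, then \eqref{NS} has a smooth solution with this datum, and $\nabla v\prec\Omega$.
\item Let $\nabla v,\nabla v'\prec\Omega$, $f(0)\prec X$ and $F\prec X/\tau$. If $(\partial_t+v\cdot\nabla)f=F$ or $(\partial_t+v\cdot\nabla+\LL+\CC_{v,v'})f=F$, then $f\prec X$. The inverse flow $\Phi$ of $v$ satisfies $\nabla\Phi-I\prec\tau\Omega$.
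\item Let $F(x,z)$ be periodic with zero mean in $z\in\T^3$, with all $z$-derivatives $\prec X$. Let $\nabla\Phi-I\prec\lambda^{-c}$, and let $\mu\in[\lambda^{1+c},\lambda^2]$ be an integer. Then $f=F(x,\mu\Phi)$ satisfies $\RR f\prec_\mu X/\mu$ and $\int f\prec\lambda X/\mu$.
\item Let $(v,R)$ be a subsolution and $v'$ a solution, with $\nabla v,\nabla v'\prec\Omega$ and $R\prec\rho$. Suppose $v-v'=\PP\dv Z_0$ initially, with $Z_0\prec X$. Then $v-v'=\PP\dv Z$, where
\[
(\partial_t+v\cdot\nabla+\LL+\CC_{v,v'})Z=R,\qquad Z(0)=Z_0,\qquad Z\prec X+\tau\rho.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Parts (a) and (b) are the local existence and transport--diffusion estimates in $C^{k+\nu}$ of \cite{DR} and \cite[Appendix B]{BDSV}. The term $\CC_{v,v'}$ is absorbed by Gronwall's inequality and induction on $k$. Part (c) is the stationary phase estimate \cite[Appendix C]{BDSV}, applied to the Fourier series in $z$. For (d), define $Z$ by the stated equation. By the computation in Lemma \ref{diff}, $\PP\dv Z$ and $v-v'$ solve the same linear equation with the same datum.
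\end{proof}

The logarithmic derivatives of $\Omega,\rho,\lambda$ for a scale are $O(\Omega\log\lambda)$. So these functions change by a factor $1+o(1)$ on intervals of length $O(\lambda^{-c}/\Omega)$.

\subsection{Mollification and gluing}
Let $\bar v=P_{K\lambda}v$. It is a subsolution with stress
\[
\bar R=P_{K\lambda}R+Q,\qquad Q=\bar v\otimes\bar v-P_{K\lambda}(v\otimes v)+\RR(\partial_tP_{K\lambda})v.
\]
The usual mollification estimates give, with $\prec\,=\,\prec_{K\lambda}$,
\begin{equation}\label{moll}
\begin{gathered}
\nabla\bar v\prec\Omega,\qquad Q\prec\rho/K^2,\qquad\|\bar v-v\|_\infty\lesssim\sqrt\rho/K,\\
\big|\|\bar v\|_2^2-\|v\|_2^2\big|\lesssim\rho/K^2,\qquad\big|\|\bar v\|_\alpha^2-\|v\|_\alpha^2\big|\lesssim\lambda^{2\alpha}\rho.
\end{gathered}
\end{equation}
These hold for $K=1$ as well.

Put $\tau=1/(K^2\Omega)$ and $\mathsf s(t)=-\int_t^T\tau^{-1}$, and define $t_i$ by $\mathsf s(t_i)=i$ for integers $i\le0$. Take a partition of unity $\zeta_i=\zeta(\mathsf s-i)$ with $\zeta$ supported in $[-\frac1{10},\frac{11}{10}]$. Let $v_i$ be the solution with $v_i(t_{i-1})=\bar v(t_{i-1})$. By Lemma \ref{tools}, on the support of $\zeta_i$,
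\[
\bar v-v_i=\PP\dv Z_i,\qquad Z_i\prec\tau\rho,\qquad(\partial_t+\bar v\cdot\nabla)Z_i-\bar R\prec\rho/K^2.
\]
Here we used $(K\lambda)^{2\alpha}\le\Omega$. By \eqref{gap}, $\Gamma$ changes by a factor $1+o(1)$ on this interval, so $\|Z_i\|_1\lesssim c_0\tau\Gamma$.

The field $\tilde v=\sum\zeta_iv_i$ is a subsolution whose stress is supported in the intervals $|\mathsf s-i|\le\frac1{10}$. There it equals
\[
\tilde R=\dot\zeta_i(Z_{i-1}-Z_i)-\zeta_i\zeta_{i-1}\,d\otimes d,\qquad d=v_i-v_{i-1}\prec\sqrt\rho/K.
\]
Let $D_t=\partial_t+\tilde v\cdot\nabla$. The equation for $d$ gives $D_td\prec\Omega\sqrt\rho$. Consequently
\[
\nabla\tilde v\prec\Omega,\qquad\tilde R\prec\rho,\qquad D_t\tilde R\prec\rho/\tau,\qquad\|\tilde R\|_1\lesssim c_0\Gamma.
\]
Integrating by parts against $Z_i$ shows that passing from $\bar v$ to $\tilde v$ changes $\|\cdot\|_2^2$ by $\prec\rho/K^2$ and $\|\cdot\|_\alpha^2$ by $\prec\lambda^{2\alpha}\rho$. So $\tilde\Gamma=E-\|\tilde v\|_2^2$ equals $(1+o(1))\Gamma$, and $\dot{\tilde\Gamma}\prec\Omega\rho$ by \eqref{bal}.

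\subsection{The perturbation}
We recall the Mikado flows of \cite{DS}. There are a finite set of rational unit vectors $\xi$, a number $r_0\in(0,1)$, and smooth functions $c_\xi$ with
\begin{equation}\label{geom}
\mathsf M=\sum_\xi c_\xi(\mathsf M)^2\,\xi\otimes\xi\qquad\text{for symmetric $\mathsf M$ with }|\mathsf M-I|\le r_0.
\end{equation}
There are also smooth $\psi_\xi$ on $\T^3$ with disjoint supports, zero mean, $\int\psi_\xi^2=1$ and $\xi\cdot\nabla\psi_\xi=0$. We write $\psi_\xi\xi=\curl\Psi_\xi$ with $\Psi_\xi$ of zero mean.

Take $0\le\varphi\le1$, supported in $(-\frac12,\frac12)$ and equal to one on $[-0.45,0.45]$. Following \cite{BDSV}, put $\varphi_i=\varphi(\mathsf s-i-\frac1{10}\sin x_1)$. These functions have disjoint supports, $\sum\varphi_i^2=1$ on the support of $\tilde R$, and $\sum\int\varphi_i^2\ge\frac12$. Define
\[
\varrho=\frac4{r_0}\Big(|\tilde R|^2+(c_0\rho/K)^2\Big)^{1/2}+\varrho_0(t),
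\]
where $\varrho_0$ is determined by $\int\sum\varphi_i^2\tr(\varrho I-\tilde R)=\tilde\Gamma-\rho'/2$. If $c_0$ is small, then $0\le\varrho_0\le\rho$, and $\dot\varrho_0\prec\rho/\tau$.

Let $\Phi_i$ be the inverse flow of $\tilde v$ from time $t_i$, and $\mu_i=\lceil\lambda(t_i)^{1+\epsilon}\rceil$. We write $\mu$ for $\mu_i$ in estimates. Set
\[
a_{i\xi}=\varphi_i\varrho^{1/2}c_\xi\big(\nabla\Phi_i(I-\tilde R/\varrho)\nabla\Phi_i^T\big),\qquad b_{i\xi}=a_{i\xi}\nabla\Phi_i^{-1}\xi,
\]
\[
w=\sum\mu_i^{-1}\curl\big(a_{i\xi}\nabla\Phi_i^T\Psi_\xi(\mu_i\Phi_i)\big)=w_o+w_c,\qquad
w_o=\sum b_{i\xi}\psi_\xi(\mu_i\Phi_i),
\]
and $v'=\tilde v+w$. By \eqref{geom}, $\sum b_{i\xi}\otimes b_{i\xi}=\sum\varphi_i^2\varrho I-\tilde R$. Since $\varrho\gtrsim\rho/K$ and $\|\tilde v\|_\infty\prec\Omega$, the chain rule gives
\[
a_{i\xi}\prec_{K^2\lambda}\sqrt\rho,\qquad D_ta_{i\xi}\prec_{K^2\lambda}K^3\Omega\sqrt\rho,\qquad
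w\prec_\mu\sqrt\rho,\qquad w_c\prec_\mu K^2\lambda^{-\epsilon}\sqrt\rho.
\]

\subsection{The Reynolds stress and the kinetic energy}
The field $b_{i\xi}$ is orthogonal to the gradient of $\psi_\xi(\mu_i\Phi_i)$. Therefore
\[
\NN(v')=\PP\Big[D_tw+w\cdot\nabla\tilde v+\sum(\psi_\xi^2-1)(\mu_i\Phi_i)\dv(b_{i\xi}\otimes b_{i\xi})+\dv(w\otimes w-w_o\otimes w_o)\Big]+\LL w.
\]
Since $D_t\Phi_i=0$ and $\lambda\rho=\Omega\sqrt\rho$, the first three terms are of the form in Lemma \ref{tools}(c), with $X=K^3\Omega\sqrt\rho$. Also $\RR\LL w\prec_\mu\mu^{2\alpha-1}\sqrt\rho$ and $\mu^{2\alpha}\le\Omega$. This yields a stress
\[
R'\prec_\mu K^3\lambda^{-\epsilon}\rho,\qquad\text{and}\qquad\nabla v'\prec_\mu\lambda^\epsilon\Omega.
\]
So $\|R'\|_\infty\le\rho'/K$ and $\|\nabla v'\|_\infty\le\Omega'$.

Integration by parts bounds $\int\tilde v\cdot w$ by $\prec\lambda^{-\epsilon}\rho$. Together with Lemma \ref{tools}(c) and the choice of $\varrho_0$, this shows that $\Gamma'=E-\|v'\|_2^2$ satisfies $\Gamma'-\rho'/2\prec K^2\lambda^{-\epsilon}\rho$. Hence $\rho'/4\le\Gamma'\le\rho'$ and $\|R'\|_1\le c_0\Gamma'$.

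In the same way $\|v'\|_\alpha^2-\|\tilde v\|_\alpha^2\prec\mu^{2\alpha}\rho$. Since $2\alpha<1$, \eqref{incr} follows. Finally \eqref{bal} gives
\[
|\dot\Gamma'|\le3\Omega\rho+2\Omega'\rho'/K+2\lambda^{2\alpha+\epsilon}\rho\le\Omega'\rho'.
\]
All constants are independent of the scale, and $\lambda\ge1/T_*$ is large. This proves Proposition \ref{P2}. \qed

\section{Proof of Proposition \ref{P3}}\label{s6}
We work with piecewise smooth solutions of \eqref{NS}, and replace each jump by finitely many smaller ones.

\subsection{Choice of parameters}
We may assume $\eta<1-2\alpha$. Put $b_0=\frac12-\alpha$, $B=4/b_0$ and $\beta=(1-2\alpha-\eta)/8$. Fix an integer $N\ge(B+1)/b_0$, and then $\epsilon_1>0$ with $4(N+B)\epsilon_1\le\min(\epsilon,\eta,b_0)$. Let
\[
b=1-2\alpha-B\epsilon_1\ge b_0,\qquad\theta=\lambda^{-\epsilon_1}.
\]
By Bernstein's inequality and Lemma \ref{tools}(a), there are constants $C_k$ with the following property. If $\|\nabla f\|_\infty\le\Omega$, the solution $v$ with datum $P_\lambda f$ satisfies
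\begin{equation}\label{reg}
\|\nabla^kv(t)\|_\infty\le C_k\lambda^{k-1}\theta^{-1/32}\Omega\qquad(k\ge1,\ 0\le t\le\theta^{1/2}/\Omega).
\end{equation}
A field $u$ is \emph{$(a,\lambda)$-regular} if $\|\nabla^ku\|_\infty\le C_ka\lambda^k$ for all $k\ge1$, with these same constants. The property persists when $\lambda$ and $a\lambda$ are increased.

Let $a\ge\lambda^{2\alpha+\eta-1}$. An \emph{$(a,\lambda)$-jump} consists of a field $u^-$ and a solution $v$ on a time window of length $\mathsf T=\theta/(a\lambda)$, which we translate to $[0,\mathsf T]$. We require that $u^-$ and all $v(t)$ are $(a,\lambda)$-regular, and that
\[
\|\RR(v(0)-u^-)\|_\infty\le\theta a/\lambda.
\]

\subsection{Resolving one jump}
\begin{lem}\label{jump}
Let $\lambda$ be large. For every $(a,\lambda)$-jump there is a piecewise smooth solution $u$ on its window, with $u(0-)=u^-$ and $u=v$ on $(\frac34\mathsf T,\mathsf T]$, such that
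\[
\|u-v\|_\infty\le\theta^{-\beta/2}a,\qquad\|\RR(u-v)\|_\infty\le a/\lambda,\qquad\int_0^{\mathsf T}\|u-v\|_\alpha^2\le a\lambda^{-b}.
\]
Each of its finitely many discontinuities is an $(a',\lambda')$-jump whose window lies in the following interval of smoothness. Moreover
\[
a'=\theta^\beta a,\qquad\theta^{-1/4}\lambda\le\lambda'\le\lambda^{3/2},\qquad\sum a'(\lambda')^{-b}\le\tfrac14a\lambda^{-b}.
\]
\end{lem}
\begin{proof}
\emph{The waves.} Let $Z_0=\RR(v(0)-u^-)$. Interpolation with the regularity bounds gives $Z_0\prec_\lambda\theta a/\lambda$. Put $\mu=\lceil\theta^{-B}\lambda\rceil$. For each $\xi$ in \eqref{geom}, choose $k_\xi\in\mathbb Z^3\setminus\{0\}$ orthogonal to $\xi$.

Take cutoffs $0\le\zeta_\xi(t)\le1$ with disjoint supports in $(0,\mathsf T/2)$. Each equals one on an interval of length comparable to $\mathsf T$, and passes to zero on two \emph{ramps} of length $\theta^{-2}/(a\mu)$, where $|\dot\zeta_\xi|\lesssim\theta^2a\mu$. With $c=\theta a/(r_0\lambda)$, \eqref{geom} provides $b_\xi(x)\prec_\lambda a$ such that
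\begin{equation}\label{match}
\sum_\xi\tfrac12b_\xi^2\,\xi\otimes\xi\int\zeta_\xi^2\,dt=cI-Z_0.
\end{equation}

The unknowns are a symmetric matrix $Z(x,t)$, a map $\Phi(x,t)$, and potentials $A_\xi(x,t,z)$, periodic with zero mean in $z\in\T$. We write $\langle\cdot\rangle$ for the mean in $z$ and drop the index $\xi$. Define
\[
\bar u=v-\PP\dv Z,\qquad\phi=k\cdot\Phi,\qquad\nabla_\mu=\nabla+\mu\nabla\phi\,\partial_z,\qquad W=\mu^{-1}\nabla_\mu\times A.
\]
The point is that the self-advection
\[
W\cdot\nabla_\mu W=W\cdot\nabla W+(\nabla\phi\cdot\curl A)\,\partial_zW
\]
contains no factor $\mu$. Its mean is $\dv\langle W\otimes W\rangle$. Put
\[
F=2W\cdot\nabla\bar u+W\cdot\nabla_\mu W-\dv\langle W\otimes W\rangle.
\]
The operator $\mu^{-2}\nabla_\mu^2$ equals $|\nabla\phi|^2\partial_z^2$ plus terms of relative size $\lambda/\mu$. Let $\mathsf H$ be the sum of the first $N$ terms of the Neumann series for $\mu^{-2}\nabla_\mu^2\mathsf H=F$, on functions with zero mean in $z$. Consider the system
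\begin{equation}\label{wkb}
\begin{aligned}
(\partial_t+v\cdot\nabla+\LL+\CC_{v,\bar u})Z&=\textstyle\sum_\xi\zeta_\xi^2\langle W_\xi\otimes W_\xi\rangle,&Z(0)&=Z_0,\\
(\partial_t+\bar u\cdot\nabla)\Phi&=0,&\Phi(0)&=x,\\
(\partial_t+\bar u\cdot\nabla)A+(\nabla\bar u)^TA&=\mu^{-1}\nabla_\mu\times\mathsf H,&A(0)&=b_\xi\frac{\xi\times k}{|k|^2}\sin z.
\end{aligned}
\end{equation}

We solve it approximately. Let $\Phi_v$ be the inverse flow of $v$, and let $X=(\lambda Z/a,\ \lambda(\Phi-\Phi_v),\ A/a)$. Then \eqref{wkb} reads
\[
(\partial_t+v\cdot\nabla)X=a\lambda\,\mathcal F(X).
\]
The map $\mathcal F$ is composed of products, the operators $\lambda^{-1}\nabla$, $\partial_z^{\pm1}$, $\langle\cdot\rangle$ and $\LL/(a\lambda)$, multipliers of order zero, division by $|\nabla\phi|^2$, and coefficients $\prec_\lambda1$. Let $\prec_\lambda$ include all $z$-derivatives, at no cost. Suppose that $X,X'\prec_\lambda1$ and that their second components are $\prec_\lambda\theta$. Then $\mathcal F(X)\prec_\lambda1$, and $X-X'\prec_\lambda\iota$ implies $\mathcal F(X)-\mathcal F(X')\prec_\lambda\iota$.

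Let $X^0$ be the initial datum transported by $v$, and solve $(\partial_t+v\cdot\nabla)X^{n+1}=a\lambda\mathcal F(X^n)$ with the same datum. Since $a\lambda\mathsf T=\theta$, Lemma \ref{tools}(b) gives $X^{n+1}-X^n\prec_\lambda\theta^{n+1}$. We take $X=X^N$. It solves the normalized system up to an error $\prec_\lambda a\lambda\theta^N$, and $X-X^0\prec_\lambda\theta$. In particular $Z\prec_\lambda\theta a/\lambda$, and
\[
W-(b_\xi\circ\Phi_v)\,\xi\cos z\prec_\lambda\theta a.
\]
Integrate the first equation of \eqref{wkb} along the flow of $v$ and use \eqref{match}. This gives
\begin{equation}\label{mism}
Z(\mathsf T/2)-cI\prec_\lambda\theta^2a/\lambda.
\end{equation}

\emph{The residual.} Let $w_\xi=W_\xi(x,t,\mu\phi_\xi)=\mu^{-1}\curl[A_\xi(x,t,\mu\phi_\xi)]$ and $\tilde u=\bar u+\sum\zeta_\xi w_\xi$. Then $\tilde u(0)=u^-$ and $\nabla\tilde u\prec_\mu a\mu$. For any vector field $\mathsf A$,
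\[
(\partial_t+\bar u\cdot\nabla)\curl\mathsf A-\curl\mathsf A\cdot\nabla\bar u=\curl\big[(\partial_t+\bar u\cdot\nabla)\mathsf A+(\nabla\bar u)^T\mathsf A\big].
\]
We use this, the last two equations of \eqref{wkb}, and $\curl\curl=\nabla\dv-\Delta$. They give
\[
\PP\big[\partial_tw+\bar u\cdot\nabla w+w\cdot\nabla\bar u+w\cdot\nabla w\big]=\PP\dv\big[\langle W\otimes W\rangle+R_\xi\big],\qquad R_\xi\prec_\mu\theta^Na^2.
\]
Indeed, the errors in those two equations contribute $\mu^{-1}\curl$ of a field $\prec_\mu\mu\theta^Na^2$. The remainder of the Neumann series is $\prec_\lambda\theta^Na^2\lambda$ with zero mean in $z$, so Lemma \ref{tools}(c) applies to it.

By Lemma \ref{diff} and the first equation of \eqref{wkb}, $\NN(\bar u)$ cancels the mean terms up to a stress $\prec_\lambda\theta^Na^2$. Further, $\RR\LL w\prec_\mu a\mu^{2\alpha-1}\le\lambda^{-\eta}a^2\le\theta^Na^2$. The remaining terms of $\NN(\tilde u)$ are
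\[
\dot\zeta w+(\zeta^2-\zeta)\PP\big(w\cdot\nabla w-\dv\langle W\otimes W\rangle\big),
\]
and they are supported on the ramps. Thus $\tilde u$ is a subsolution with stress $\prec_\mu\theta^2a^2$ on the ramps and $\prec_\mu\theta^Na^2$ elsewhere.

\emph{The new jumps.} Divide $[0,\mathsf T/2]$ into $O(\theta^{-B})$ intervals of length comparable to $\tau=\theta/(a\mu)$. On each, let $u$ be the solution starting from $P_{\mu/\theta}\tilde u$. On $[\mathsf T/2,3\mathsf T/4]$ let $u$ be the solution starting from $P_{\theta^{-1/4}\lambda}\bar u(\mathsf T/2)$. Afterwards let $u=v$.

The truncation errors are smaller than any power of $\theta$, because we control all derivatives. Lemma \ref{tools}(d) and \eqref{mism} therefore give three kinds of jumps. The table lists their number, the size of $\RR$ applied to the jump, and our choice of $\lambda'$.
\[
\begin{array}{l|c|c|c}
&\text{number}&\text{size}&\lambda'\\\hline
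\text{after an interval meeting a ramp}&O(\theta^{-3})&\prec\theta^3a/\mu&\theta^{-1}\mu\\
\text{other jumps in }[0,\mathsf T/2]&O(\theta^{-B})&\prec\theta^Na/\mu&\theta^{3-N}\mu\\
\text{at time }3\mathsf T/4&1&\prec\theta^2a/\lambda&\theta^{-1/4}\lambda
\end{array}
\]
In each case $\theta'=(\lambda')^{-\epsilon_1}\in[\theta^{3/2},\theta]$ and $a'=\theta^\beta a\ge\theta^{1/8}a$. We check the definition of an $(a',\lambda')$-jump.
\begin{itemize}
\item The size is at most $\theta'a'/\lambda'$, since $\theta'a'\ge\theta^{13/8}a$.
\item The new window $\theta'/(a'\lambda')$ is $o(\tau)$ in the first two cases and $o(\mathsf T)$ in the third.
\item The states on both sides are $(a',\lambda')$-regular. For $u^-$ and $v$ this is inherited. For the other states apply \eqref{reg} at frequency $\mu/\theta$ with $\Omega=\theta^{-1/32}a\mu$, or at frequency $\theta^{-1/4}\lambda$ with $\Omega=\theta^{-1/32}a\lambda$.
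\item We have $a'\ge(\lambda')^{2\alpha+\eta-1}$, by the choice of $\beta$.
\end{itemize}
By the choice of $B$ and $N$,
\[
\sum a'(\lambda')^{-b}\le C\big(\theta^{Bb-3}+\theta^{Nb-B}+\theta^{b/4}\big)a\lambda^{-b}\le\tfrac14a\lambda^{-b}.
\]
Finally $u-v\prec_\mu a$ and $\RR(u-v)\prec_\mu\theta a/\lambda$. Since $\mathsf Ta^2\mu^{2\alpha}\lesssim\theta a\lambda^{-b}$, the three stated bounds follow.
\end{proof}

\subsection{Iteration}
The states in Lemma \ref{jump} are always regular with the same constants $C_k$, so the lemma can be iterated. Start from one $(a,\lambda)$-jump, and let $u_n$ be the function obtained after resolving $n$ generations. The windows of a generation are disjoint, and each lies in the window of its parent. Hence
\[
\int\|u_{n+1}-u_n\|_\alpha^2\le4^{-n}a\lambda^{-b}.
\]
Along each branch, $\theta^{-\beta/2}a$ and $a/\lambda$ decrease at least by a factor $2$ per generation. So $u_n$ converges uniformly and in $L^2_tH^\alpha$. The heights of its jumps tend to zero. Moreover $\NN(u_n)$ is a sum of terms $\PP\dv Z\,\delta_t$ with $\sum\|Z\|_\infty\le4^{-n}a\lambda^{-b}$. The limit $u$ is therefore a continuous weak solution on the window, with $u(0)=u^-$, $u(\mathsf T)=v(\mathsf T)$ and
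\begin{equation}\label{res}
\|u-v\|_\infty\le2\theta^{-1}a,\qquad\|\RR(u-v)\|_\infty\le2a/\lambda,\qquad\int\|u-v\|_\alpha^2\le4a\lambda^{-b}.
\end{equation}

Now let $(v,R)$ be as in Proposition \ref{P3}, and let $\bar v=P_\lambda v$ as in \eqref{moll} with $K=1$. Divide $(0,T]$ into intervals of length comparable to $\theta/\Omega$. On each, let $u^0$ be the solution starting from $\bar v$. By Lemma \ref{tools}(d), $\RR(u^0-\bar v)\prec_\lambda\theta\rho/\Omega$. By \eqref{reg}, the discontinuities of $u^0$ are $(a,\lambda)$-jumps with $a=\sqrt\rho/\theta$, the parameters being evaluated at the preceding grid point. Their windows have length $\theta^2/\Omega$.

Resolve all these jumps, and call the result $u$. In the squared norms we integrate the cross terms by parts, using \eqref{moll}, the bound on $\RR(u^0-\bar v)$, and the second bound in \eqref{res}. This gives
\[
\|u-v\|_\infty^2+\big|\|u\|_2^2-\|v\|_2^2\big|\lesssim\theta^{-4}\rho,\qquad
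\|u\|_\alpha^2\le\|v\|_\alpha^2+C\theta^{-2}\lambda^{2\alpha}\rho+\|u-u^0\|_\alpha^2.
\]
The integral of the last term over a window is at most $4a\lambda^{-b}=4\mathsf T\theta^{-B-3}\lambda^{2\alpha}\rho$. Every window meeting $(0,t]$ lies in $(0,2t]$. Since $(B+5)\epsilon_1\le\epsilon$, Proposition \ref{P3} follows. \qed

\appendix
\section{A weighted estimate for singular integrals}
\begin{lem}\label{weights}
Let $\mathcal K$ define a bounded convolution operator on $L^2(\R^3)$, with $|\nabla^j\mathcal K(x)|\lesssim|x|^{-3-j}$ for $x\ne0$ and $j\le2$. Let $n\in\{1,2\}$ and $n-1<\nu<n$, and let $f$ have vanishing moments of all orders less than $n$. Then
\[
\|\jx^{3/2+\nu}\mathcal K*f\|_2\lesssim\|\jx^{3/2+\nu}f\|_2.
\]
If the operator is $\nabla^2\Delta^{-1}$, then also
\[
\sup_x\jx^{3+\nu}|\mathcal K*f|\lesssim\sup_x\jx^{3+\nu}\Big(|f(x)|+\jx^{1/2}[f]_{C^{1/2}(B(x,\jx/2))}\Big).
\]
\end{lem}
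\begin{proof}
Decompose $f$ smoothly into pieces supported where $\jx\sim2^j$, with $L^1$ norms $f_j$. The sequence $2^{\nu j}f_j$ is bounded in $\ell^2$ by the first right-hand side, and in $\ell^\infty$ by the second. Consider $\jx\sim2^i$. The pieces with $|i-j|\le3$ are estimated by $L^2$ boundedness or by Schauder's estimate.

For $i>3$, subtract from $\mathcal K(x-y)$ its Taylor polynomial of degree $n-1$ at $y=0$. This does not change the integral against $f$. All remaining contributions are then bounded by
\[
2^{-3i}\Big(\sum_{j<i}2^{n(j-i)}f_j+\sum_{j\ge i}2^{(n-1)(j-i)}f_j\Big)\lesssim2^{-(3+\nu)i}\sum_j2^{-c|i-j|}2^{\nu j}f_j,
\]
where $c=\min(n-\nu,\nu-n+1)>0$. For $i\le3$ the same bound holds without subtraction. Young's inequality for sequences gives both claims.
\end{proof}

\section{Uniqueness in the subcritical range}\label{sB}
We prove Theorem \ref{main}(i) by the frequency-localized maximum principle, an idea from \cite{WZ}. Almost surely $u_0\in C^s$ for some $s$ with $\max(0,1-2\alpha)<s<1$.

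Let $f=\Delta_ju$ be a Littlewood--Paley block. Let $|f|$ attain its maximum at $x_0$, in the direction $\mathsf n$. Choose a Schwartz function $\phi\ge0$ of unit mass with Fourier support near the origin, and put $\phi_j=2^{3j}\phi(2^j\cdot)$, so that $\phi_j*f=0$. Since $2^{2\alpha j}\phi_j(y)\lesssim|y|^{-3-2\alpha}$,
\[
\mathsf n\cdot\LL f(x_0)=c_\alpha\int\frac{\mathsf n\cdot(f(x_0)-f(x_0-y))}{|y|^{3+2\alpha}}\,dy\ge c\,2^{2\alpha j}\|f\|_\infty.
\]
For a smooth solution $u$, the standard commutator and pressure estimates \cite[Chapters 2 and 7]{BCD} then give
\[
\tfrac d{dt}\|\Delta_ju\|_\infty+c\,2^{2\alpha j}\|\Delta_ju\|_\infty\le C2^{-js}\|\nabla u\|_\infty\|u\|_{C^s}.
\]
Put $J(t)=\int_0^t\|\nabla u\|_\infty$. Gronwall's inequality gives $\|u(t)\|_{C^s}\lesssim\|u(0)\|_{C^s}e^{CJ(t)}$, and then
\[
J(t)\lesssim\|u(0)\|_{C^s}e^{CJ(t)}\sum_j2^{j(1-s)}\min(t,2^{-2\alpha j}).
\]
The sum tends to zero with $t$ because $s>1-2\alpha$. Hence the smooth solutions $u^n$ with data $P_nu_0$ exist on a common interval $[0,T]$, with $J(T)\le1$. For any Leray--Hopf solution $u$ with datum $u_0$, the relative energy inequality gives
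\[
\|u(t)-u^n(t)\|_2\le e\,\|u_0-P_nu_0\|_2,\qquad 0\le t\le T.
\]
So every such solution equals $\lim u^n$ on $[0,T]$. \qed

\end{document}
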